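\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}

\title[Pluricanonical embeddings of Shimura varieties]{Pluricanonical embeddings of compact Shimura varieties in bounded weight}
\author{Claude}
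\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth compact quotient of a bounded symmetric domain is embedded by its automorphic forms of large weight. The known bounds on the weight either depend on the lattice or grow at least quadratically with the dimension.

We prove that for irreducible lattices in the connected automorphism group the weight can be bounded in terms of the Dynkin type alone. The bound is independent of the totally real field, and hence of the dimension. For arbitrary lattices we show that a weight logarithmic in the dimension gives an embedding.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a bounded symmetric domain of dimension $n$ and let $\Gamma\subset\Aut(D)$ be a torsion free cocompact lattice. We call $X=\Gamma\backslash D$ a \emph{compact quotient} of $D$. The sections of $mK_X$ are the automorphic forms of weight $m$. They embed $X$ when $m$ is large, and it is a classical problem to say how large; see \cite{Kol95} and \cite[Problem 2]{Wu15}.

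For curves $m\geq3$ suffices, and for surfaces $m\geq 5$ suffices by Bombieri's theorem \cite{Bom73}; see \cite{Yeu16} for sharper results on two-dimensional ball quotients. In higher dimension there are two kinds of results. Some involve the injectivity radius or a similar invariant of $\Gamma$, as in \cite{HT00}, \cite{Wu15} and, in the presence of cusps, \cite{Mem23}. The others come from the theory of adjoint systems, where the work of Angehrn and Siu \cite{AS95} was recently improved to a linear bound by Han \cite{Han26}, and then to the following statement.

\begin{thm*}[\cite{OAI26}]
If $L$ is ample on a smooth projective $n$-fold $X$, then $K_X+mL$ is globally generated for $m\geq n+1$.
\end{thm*}

By Castelnuovo--Mumford regularity, $mK_X$ is then very ample for $m\geq n^2+3n+4$. We know no better bound valid for all compact quotients. For quotients of $\mathbb{C}^n$ the dimension plays no role, since by Lefschetz's theorem theta functions of order $3$ embed every abelian variety. This suggests two questions.

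\begin{question}\label{q1}
Is there a weight that embeds all smooth compact Shimura varieties of a given Dynkin type, over all totally real fields?
\end{question}

\begin{question}\label{q2}
Is there a weight that embeds all compact quotients?
\end{question}

We answer Question \ref{q1} in the affirmative. Write $D=D_1\times\dots\times D_s$ with irreducible factors. If $\Gamma$ is an irreducible lattice in the identity component $\Aut^0(D)$, then the groups $\Aut^0(D_i)$ all have the same Dynkin type.

\begin{thm}\label{thm1}
Let $\Gamma\subset\Aut^0(D)$ be irreducible and set $g=\dim\Aut^0(D_1)$. Then $mK_X$ is very ample for all $m\geq750g^3$.
\end{thm}

The number $s$ of factors is arbitrary. Without any assumption on the lattice, which may be reducible and may permute the factors, we obtain the following.

\begin{thm}\label{thm2}
On every compact quotient $X$ of dimension $n$, the divisor $mK_X$ is very ample for all $m\geq900\log_2(2n)$. If $D$ is irreducible of rank $r$, then $mK_X$ is very ample for all $m\geq2200\log_2(2r)$.
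\end{thm}

For instance, weight $4400$ embeds all compact quotients of all Lie balls. We have not optimized the constants. We are not able to remove the logarithm, so Question \ref{q2} remains open.

Both theorems come from a numerical criterion. For an ample divisor $L$ and a point $x$, set
\[
\sigma_j(x)=\min\bigl\{(L^{d}\cdot W)^{1/d} \ :\ x\in W,\ d=\dim W\geq2^j\bigr\},\qquad
\Theta(L,x)=\sum_{1\leq2^j\leq n}\frac{2^j}{\sigma_j(x)},
\]
where $W$ runs over the irreducible subvarieties.

\begin{thm}\label{thm3}
Let $X$ be a compact quotient with $\Theta(K_X,x)\leq\theta$ for all $x\in X$. Then $mK_X$ is very ample for all $m\geq20\theta+4$.
\end{thm}

Section \ref{cutting} constructs isolated singularities of degree about $10\,\Theta$. Section \ref{twisted} uses twists by flat bundles to separate points and tangent vectors, and proves Theorem \ref{thm3}. Section \ref{degrees} bounds the degrees of subvarieties by Schubert calculus, and Theorem \ref{thm2} follows from Proposition \ref{schubert}. Section \ref{irreducible} obtains a better bound from the Ax--Schanuel theorem, and Theorem \ref{thm1} follows from Proposition \ref{scales}.

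\section{Cutting log canonical centres}\label{cutting}

In this section $X$ is any smooth complex projective $n$-fold and $L$ is ample. All valuations are quasi-monomial, the trivial one is allowed, and $A(v)$ denotes the log discrepancy.

\begin{defin}
A \emph{boundary} is a formal product $\fa=\prod\fb_i^{q_i}$, where $q_i\in\R_{\geq0}$ and $\fb_i$ is the base ideal of a nonzero subspace of $H^0(j_iL)$. Its \emph{degree} is $\sum q_ij_i$. It is \emph{lc at $x$} if $A(v)\geq v(\fa)$ for all $v$ whose centre contains $x$, and \emph{klt at $x$} if the inequality is strict for the nontrivial ones. A valuation giving equality is an \emph{lc place}, and its centre is an \emph{lc centre}. In particular we count $X$ as an lc centre.
\end{defin}

We will minimize a log discrepancy plus the logarithm of an exponential sum of vanishing orders. This idea is not ours: to our knowledge it is the strategy of \cite{OAI26}, and functionals of this shape appear in \cite{HL24}. The passage from a general point to a special one is that of \cite{AS95}, and the use of the summation formula in the next lemma follows \cite{XZ21}.

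\begin{lem}\label{minimax}
Let $\fa$ be klt at $y$, let $\fb_0=\OO_X,\fb_1,\dots,\fb_N$ be nonzero ideals, and let $\beta>0$ and $c_i\in\R$. Set
\[
P=\Bigl\{q\in\R_{\geq0}^{N+1} : \fa\prod\fb_i^{q_i}\text{ is lc at }y\Bigr\}.
\]
Then
\begin{equation}\label{dual}
\min_v\Bigl(A(v)-v(\fa)+\log\sum_i e^{-\beta v(\fb_i)-c_i}\Bigr)=\max_p\Bigl(-\sum_ip_i(\log p_i+c_i)\Bigr),
\end{equation}
where the centre of $v$ contains $y$, and $p$ is a probability vector with $\beta p\in P$. If $v$ attains the minimum and $p$ is the probability vector proportional to $(e^{-\beta v(\fb_i)-c_i})_i$, then $\fa\prod\fb_i^{\beta p_i}$ is lc at $y$ and $v$ is an lc place of it.
\end{lem}

\begin{proof}
For all admissible $v$ and $p$ we have
\begin{equation}\label{weak}
\begin{gathered}
A(v)-v(\fa)\geq\beta\sum p_iv(\fb_i),\\
\log\sum e^{-\beta v(\fb_i)-c_i}\geq-\sum p_i\bigl(\log p_i+c_i+\beta v(\fb_i)\bigr).
\end{gathered}
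\end{equation}
This gives the inequality $\geq$ in (\ref{dual}).

Fix a log resolution $Y$ of all the ideals. Then $P$ is defined by finitely many inequalities $\sum q_i\ord_E(\fb_i)\leq a_E$ with $a_E>0$. Since $\fb_0=\OO_X$, some admissible $p$ has all its entries positive. By Lagrange duality there are $\lambda_E\geq0$ such that the maximum equals $a+\log\sum e^{-\beta u_i-c_i}$, where $a=\sum\lambda_Ea_E$ and $u_i=\sum\lambda_E\ord_E(\fb_i)$. Note that $\sum q_iu_i\leq a$ on $P$. It suffices to find a single $v$, with centre containing $y$, such that
\begin{equation}\label{single}
A(v)-v(\fa)\leq a\qquad\text{and}\qquad v(\fb_i)\geq u_i\ \text{ for all }i.
\end{equation}

If $u=0$, take the trivial valuation. Suppose next that $u\neq0$ is rational. Rescaling $(u,a)$, we may assume that each nonzero $u_i$ is $1/m_i$ with $m_i\in\N$. Let $\fc=\sum\fb_i^{m_i}$, the sum being over these indices. The summation formula for multiplier ideals \cite{Tak06}, \cite{JM08} states that
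\[
\J(\fa\cdot\fc^t)=\sum_{\sum t_i=t}\J\Bigl(\fa\prod\fb_i^{m_it_i}\Bigr).
\]
(We need only the inclusion $\subset$, for which the exponents of $\fa$ may be raised slightly to rational numbers.) For $t>a$ every summand lies in $\fm_y$. So the log canonical threshold of $\fc$ with respect to $\fa$ at $y$ is at most $a$. A valuation computing it, normalized by $v(\fc)=1$, satisfies (\ref{single}).

Retracting $v$ to a monomial valuation on $Y$ preserves (\ref{single}). Since $\fa$ is klt at $y$, the monomial valuations with centre containing $y$ and $A(v)-v(\fa)\leq a$ form a compact set. The case of real $u$ therefore follows by approximation from below.

Finally, for optimal $v$ and $p$ both inequalities in (\ref{weak}) are equalities. The second equality determines $p$, and the first says that $v$ is an lc place.
\end{proof}

\begin{prop}\label{cut}
Let $\fa$ be lc at $x$, with an lc centre $W\ni x$ of dimension $d\geq1$, and let $\mu>0$. Then there is a boundary of degree at most $\deg\fa+(d+2)/\mu$ which is lc at $x$ and has an lc centre $W'\ni x$ such that either $W'=\{x\}$, or $k=\dim W'\geq1$ and $L^k\cdot W'\leq(3\mu)^k$.
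\end{prop}

\begin{proof}
The new boundary will be $\fa^{1-\varepsilon}\fc$ with $\deg\fc\leq(d+2)/\mu$. Multiplying $L$ and $\mu$ by the same integer, we may assume that $L$ is very ample.

We use constants $0<\beta_0<\beta_1$, $J\in\N$ and $0<\varepsilon<1$, to be chosen below. Let $F$ consist of a complete flag in $H^0(jL)$ for each $0\leq j\leq J$, and let $\fb_{j,i}$ be the base ideal of its member of dimension $i\geq1$. For $\beta\in[\beta_0,\beta_1]$ set
\begin{gather*}
Z=\sum_{j,i}e^{-\beta(v(\fb_{j,i})+\mu j)},\\
\Phi(\beta,F,v)=A(v)-(1-\varepsilon)v(\fa)+\log Z+(d+2)\log\beta.
\end{gather*}
The term $j=0$ shows that $Z\geq1$.

\smallskip
\emph{Step 1: the constants.}
For $1\leq k\leq n$ set $N_k=\lceil(3\mu)^k\rceil$ and
\[
E_k(\beta,J)=(1-e^{-\beta\mu})\sum_{N_k\leq l\leq J/2}N_k\frac{(l-N_k)^k}{k!}\,e^{-\beta\mu l}.
\]
As $\beta\to0$ we have $\beta^kE_k(\beta,\infty)\to N_k/\mu^k\geq3^k$. Choose $\beta_1\leq1/100$ such that $\beta^kE_k(\beta,\infty)>2.9^k$ for all $k$ and all $\beta\leq\beta_1$.

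There is a constant $C$ with $\sum_{j\geq0}h^0(W,jL)e^{-\beta\mu j}\leq C\beta^{-d-1}$ for $\beta\leq1$. Choose $\beta_0<\beta_1$ with $\log(C\beta_0)+1<(d+2)\log\beta_1$. Then choose $J$ such that, for all $k$ and all $\beta\in[\beta_0,\beta_1]$,
\begin{equation}\label{constants}
\beta^kE_k(\beta,J)>2.9^k,\qquad\sum_{j>J/2}h^0(X,jL)e^{-\beta\mu j}<\frac1{100}.
\end{equation}

Let $v_W$ be an lc place of $\fa$ with centre $W$, and take flags $F$ passing through the kernels of the restrictions to $W$. For $v=Tv_W$ and $\beta=\beta_0$, the limit of $Z$ as $T\to\infty$ is at most $C\beta_0^{-d-1}$, while $A(v)-(1-\varepsilon)v(\fa)=\varepsilon Tv_W(\fa)$. Taking $T$ large and then $\varepsilon$ small, we get
\begin{equation}\label{test}
\Phi(\beta_0,F,Tv_W)<(d+2)\log\beta_1.
\end{equation}

\smallskip
\emph{Step 2: the minimum.}
Let $U\ni x$ be the open set where $\fa$ is lc. On $U$ the boundary $\fa^{1-\varepsilon}$ is klt. For $y\in U$, let $\varphi(F,y)$ be the minimum of $\Phi$ over $\beta$ and over the $v$ whose centre contains $y$. It exists by the compactness used in Lemma \ref{minimax}.

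By (\ref{dual}), $\varphi(F,y)$ depends only on the polyhedron $P(F,y)$ attached to $\fa^{1-\varepsilon}$ and the $\fb_{j,i}$ at $y$, and it is nondecreasing in this polyhedron. By generic log resolution and Noetherian induction, $P(F,y)$ takes finitely many values, each on a constructible set. By semicontinuity of log canonical thresholds \cite[9.5.D]{Laz04}, it can only shrink under specialization. Flag varieties are proper, so $\varphi(y)=\min_F\varphi(F,y)$ takes finitely many values and
\begin{equation}\label{closed}
\{y\in U:\varphi(y)<\varphi(x)\}\ \text{ is Zariski closed in }U.
\end{equation}

Let $(\beta,F,v)$ attain $\varphi(x)$, and let $p_{j,i}$ be the terms of $Z$ divided by $Z$. By Lemma \ref{minimax}, the boundary $\fa^{1-\varepsilon}\fc$ with $\fc=\prod\fb_{j,i}^{\beta p_{j,i}}$ is lc at $x$, and $v$ is an lc place of it. Since $\Phi\geq(d+2)\log\beta$, (\ref{test}) gives $\beta<\beta_1$. Hence $\partial\Phi/\partial\beta\geq0$, which means
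\[
\sum p_{j,i}\bigl(v(\fb_{j,i})+\mu j\bigr)\leq\frac{d+2}\beta.
\]
Therefore $\deg\fc=\beta\sum jp_{j,i}\leq(d+2)/\mu$.

\smallskip
\emph{Step 3: a perturbation.}
Let $W'$ be the centre of $v$. Assume by contradiction that $k=\dim W'\geq1$ and $L^k\cdot W'\geq N_k$. We will show that $\varphi(y)<\varphi(x)$ for general $y\in W'$. Since $x\in W'$, this contradicts (\ref{closed}).

On a suitable log resolution, $v$ is monomial along a stratum $S$, with a vector $\alpha$ of positive weights. Let $y\in W'$ be the image of a general point of $S$. At that point choose coordinates $(u,z,w)$ such that the $u_i$ define the divisors through $S$, and $z_1,\dots,z_k$ are pulled back from functions on $X$ that restrict to coordinates of $W'$ at $y$. For $\eta\geq0$ let $v_\eta$ be the monomial valuation with weights $\alpha$ on $u$, $\eta$ on each $z_i$, and $0$ on $w$. Its centre contains $y$, and
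\[
A(v_\eta)=A(v)+k\eta,\qquad v_\eta(\fa)\geq v(\fa).
\]

Order the monomials $u^az^bw^c$ first by $\alpha\cdot a$, then by $|b|=\sum b_i$, and then lexicographically. Trivialize $L$ near $y$, and let $\Lambda_j\subset\N^n$ be the set of exponents of the smallest monomials of the nonzero sections of $jL$. Then $|\Lambda_j|=h^0(jL)$ and $\Lambda_j+\Lambda_l\subset\Lambda_{j+l}$.

Choose bases realizing these exponents, and let $F'$ be the flags they span when taken in decreasing order. For small $\eta$, the values of $v_\eta$ on the base ideals of $F'$ are the numbers $\alpha\cdot a+\eta|b|$ with $(a,b,c)\in\Lambda_j$. The flags $F'$ maximize every $v(\fb_{j,i})$, so $\Phi(\beta,F',v)\leq\varphi(x)$. Thus
\[
\varphi(y)\leq\Phi(\beta,F',v_\eta)\leq\varphi(x)+\eta(k-\beta\bar b)+o(\eta),
\]
where $\bar b$ is the mean of $|b|$ over all $0\leq j\leq J$ and $(a,b,c)\in\Lambda_j$, with weights $e^{-\beta(\alpha\cdot a+\mu j)}$. It remains to prove that $\beta\bar b>k$.

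\smallskip
\emph{Step 4: the mean.}
A section not vanishing on $W'$ restricts on $S$ to a function of $z$ alone, so its exponent has the form $(0,b,0)$. The number of these exponents in $\Lambda_l$ is the rank of $H^0(X,lL)\to H^0(W',lL)$. For $l\geq N_k$ this rank is at least $N_k(l-N_k)^k/k!$, as one sees by projecting $W'$ birationally onto a hypersurface of degree at least $N_k$ in $\mathbb P^{k+1}$.

Group the exponents according to $(a,c)$. Consider a group that first occurs at a level $j_0\leq J/2$, and let $M_l$ be the number of its elements at level $j_0+l$. By additivity, $M_l$ is at least the above rank.

For any set of $M$ points of $\N^k$, the mean of $|b|$ is at least
\[
\frac k{k+1}(k!M)^{1/k}-\frac k2\ \geq\ \frac keM^{1/k}-\frac k2.
\]
To see this, compare the union of the cubes $b+[0,1)^k$ with the standard simplex of volume $M$.

Let $\pi_l$, for $0\leq l\leq J-j_0$, be the probability vector proportional to $e^{-\beta\mu l}$. Jensen's inequality and (\ref{constants}) give
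\[
\frac{\sum\pi_lM_l^{1+1/k}}{\sum\pi_lM_l}\geq\Bigl(\sum\pi_lM_l\Bigr)^{1/k}\geq E_k(\beta,J)^{1/k}>\frac{2.9}\beta.
\]
So the weighted mean of $\beta|b|$ on this group is at least $k(2.9/e-1/200)>1.05k$. By (\ref{constants}), the groups with $j_0>J/2$ carry less than $1/100$ of the total weight. Hence $\beta\bar b\geq0.99\cdot1.05\,k>k$.
\end{proof}

\begin{coroll}\label{isolated}
If $t>10\,\Theta(L,x)$, there is a boundary $\fa$ of degree less than $t$ such that $x$ is an isolated point of the zero locus of $\J(\fa)$.
\end{coroll}

\begin{proof}
Start with the trivial boundary and its lc centre $X$. When the current centre has dimension $d$ with $2^j\leq d<2^{j+1}$, apply Proposition \ref{cut} with $\mu=0.3\,\sigma_j(x)$. The new centre has dimension less than $2^j$. Since $d+2\leq3\cdot2^j$, the degree grows by at most $10\cdot2^j/\sigma_j(x)$.

We end with a boundary $\fa$ of degree at most $10\,\Theta(L,x)$, lc at $x$, with an lc place $v$ centred at $x$. Replace it by $\fa^{1-\varepsilon}\fm_x^{\delta}$, with $\delta=\varepsilon v(\fa)/v(\fm_x)$ and $\varepsilon$ small. This boundary is not klt at $x$, and it is klt on a punctured neighbourhood of $x$.
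\end{proof}

\section{Twisted pluricanonical systems}\label{twisted}

From now on $X=\Gamma\backslash D$ and $L=K_X$. If $\pi\colon X'\to X$ is finite and \'etale, the sections of $mK_{X'}$ are the sections of $mK_X$ twisted by the flat bundle $\pi_*\OO_{X'}$. We multiply two of them and take the trace. This is a nonabelian form of the multiplication of sections twisted by opposite characters, as in Lefschetz's theorem and \cite{PP03}; compare the use of Poincar\'e series in \cite{Kol95}.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $t=\lfloor10\theta\rfloor+1$ and write $m=m_1+m_2$ with $m_i\geq t+1$. By Corollary \ref{isolated} there is $\delta>0$ such that each $x$ is an isolated zero of $\J(\fa_x)$ for a boundary $\fa_x$ of degree less than $t-\delta$.

The group $\Gamma$ is finitely generated and linear, hence residually finite. So $X$ has finite \'etale covers of arbitrarily large injectivity radius $R$. The curvature is nonpositive, so a curve with a point of multiplicity $\nu$ on such a cover has area at least $\pi R^2\nu$; see also \cite{HT00}. We may therefore fix a cover $\pi\colon X'\to X$ on which the Seshadri constant of $\delta K_{X'}$ exceeds $n+1$ at every point. For all $x\in X$ and $p\in X'$, Nadel vanishing gives
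\[
H^1\bigl(X',\OO(m_iK_{X'})\otimes\J(\pi^*\fa_x\cdot\fm_p^{n+1})\bigr)=0.
\]
The multiplier ideal here lies in $\fm_p^2$, and every point of $\pi^{-1}(x)$ is an isolated zero of it. We deduce two facts.
\begin{itemize}
\item[(i)] If $\pi(p)=x$, there is a section of $m_iK_{X'}$ with any prescribed $1$-jet at $p$ which vanishes at the other points of $\pi^{-1}(x)$.
\item[(ii)] If $\pi(p)$ is not a zero of $\J(\fa_x)$, there is a section of $m_iK_{X'}$ which vanishes on $\pi^{-1}(x)$ but not at $p$.
\end{itemize}

Take $s_i\in H^0(m_iK_{X'})$ as in (i). Their product vanishes to order two on $\pi^{-1}(x)\setminus\{p\}$. So the $1$-jet of $\Tr(s_1s_2)\in H^0(mK_X)$ at $x$ is that of $s_1s_2$ at $p$, which is arbitrary. Thus $|mK_X|$ is free and defines an immersion.

Now let $y\neq x$. If $y$ is a zero of $\J(\fa_x)$, then Nadel vanishing on $X$ gives a section of $mK_X$ vanishing at $y$ but not at $x$. Otherwise pick $p$ over $y$. Take $s_2$ as in (ii), and take $s_1$ as in (i) for the point $y$, with $s_1(p)\neq0$. Then $\Tr(s_1s_2)$ vanishes at $x$ but not at $y$.
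\end{proof}

\section{The degrees of the subvarieties}\label{degrees}

Let $\check D=\prod\check D_i$ be the compact dual of $D$, and let $p_i$ be the Fano index of $\check D_i$. The next statement is a version for subvarieties of Hirzebruch's proportionality principle \cite{Hir58}.

\begin{prop}\label{schubert}
Every subvariety $W\subset X$ of dimension $d\geq1$ satisfies $K_X^d\cdot W\geq d!/16^d$. If $D$ is irreducible and $\check D$ has index $p$, then also $K_X^d\cdot W\geq p^{d-1}/8^d$.
\end{prop}

\begin{proof}
Let $M\subset\Aut(D)$ be the stabilizer of the base point $o$. Then $M=M^0\rtimes O$, where $O$ is the group of diagram automorphisms preserving the marked nodes. The group $O$ permutes the Schubert varieties of $\check D$, and on a single irreducible factor it acts through a group of order at most $2$.

Let $Z_w=\prod Z_{w_i}$ be a Schubert variety of codimension $d=\sum k_i$. Its class is represented by the average of its translates under the connected compact group. This is an invariant form, nonnegative on complex $d$-planes. Let $\omega_w$ be the $\Aut^0(D)$-invariant form on $D$ with the same value at $o$. The curvatures of corresponding homogeneous bundles on $D$ and $\check D$ are opposite at $o$. Hence, as forms,
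\begin{equation}\label{expand}
c_1(K_X)^d=\sum_wm_w\omega_w,\qquad m_w=d!\prod_i\frac{p_i^{k_i}\deg Z_{w_i}^\vee}{k_i!}.
\end{equation}
Here $Z_{w_i}^\vee$ is the dual Schubert variety, of dimension $k_i$, and its degree is taken in the minimal embedding.

We first bound these degrees. By Chevalley's formula, a Schubert variety of dimension $k\geq1$ in an irreducible factor has degree at least the number of linear extensions of an order ideal with $k$ elements in the poset of noncompact positive roots; see \cite{TY09}. Suppose that these roots have $H$ distinct heights, occurring $l_1,\dots,l_H$ times. Listing them by height gives $\prod l_j!\geq k!/H^k$ linear extensions. The number $H$ is at most $k$ and is less than the Coxeter number. The latter equals the index $p$ for Grassmannians and is at most $2p$ in all cases. So
\begin{equation}\label{hooks}
\frac{p^k\deg Z^\vee}{k!}\geq
\begin{cases}\max\{1,p/k\}^k\geq p/k&\text{for Grassmannians,}\\ 2^{-k}&\text{in all cases.}\end{cases}
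\end{equation}

Next we bound the denominators of the periods of the $\omega_w$. Work on one irreducible factor, and let $Z$ be a Schubert variety of codimension $k\geq1$. By \cite{Pit72}, the $K$-theory class of $\OO_Z$ comes from a virtual representation $\xi$ of the isotropy subgroup in the simply connected group. Its Chern character begins with $[Z]$. We modify $\xi$ so that the centre of the simply connected group acts trivially.
\begin{itemize}
\item[--] For a Grassmannian the group is $SU(p)$, with standard representation $V$. Write $\xi=\sum_{j=0}^{p-1}\xi_j$ according to the central character, and take $\sum\xi_j\otimes\psi^{p-j}V$, where $\psi$ denotes the Adams operations. This multiplies the Chern character by $p$.
\item[--] Otherwise the centre has exponent $\epsilon\leq4$, and we take $\psi^\epsilon\xi$. This multiplies the leading term by $\epsilon^k$.
\end{itemize}
Adding to this choice its transform under the diagram involution, or doubling it if there is none, makes it equivariant. For $k=0$ we take the trivial representation.

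Taking external products, we get virtual representations $\xi_w$ of $M^0$, permuted by $O$, whose Chern characters begin with $N_w[Z_w]$. Here $N_w$ is the product, over the $i$ with $k_i\geq1$, of $2p_i$ or $2\epsilon_i^{k_i}$ according to the case. By (\ref{expand}), (\ref{hooks}) and the inequality $2k\leq2^k$,
\[
m_w/N_w\geq d!/16^d.
\]
If $D$ is irreducible, then $m_w\geq p^d$ also gives $m_w/N_w\geq p^{d-1}/8^d$.

The sum of the $\xi_w$ over an $O$-orbit extends to a virtual representation of $M$. Indeed, an irreducible representation of $M^0$ extends to its stabilizer in $M$, by letting diagram automorphisms fix a highest weight vector, and one can then induce. We obtain a virtual bundle on $X$ whose Chern character form begins with $\pm N_w\sum\omega_w$, the sum being over the orbit. By the index theorem on a resolution of $W$, the number $N_w\int_W\sum\omega_w$ is an integer. These integers are nonnegative, and by (\ref{expand}) at least one of them is positive. Since $m_w$ and $N_w$ are constant on orbits, $K_X^d\cdot W\geq\min_w m_w/N_w$.
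\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $16e<44$, Proposition \ref{schubert} gives $\sigma_j(x)\geq2^j/44$. Hence $\Theta(K_X,x)\leq44\log_2(2n)$.

Suppose that $D$ is irreducible. The classification gives $n\leq pr$, so the terms with $2^j>p$ contribute at most $44\log_2(2r)$. The other terms contribute at most $8\sum dp^{1/d-1}$, where $d$ runs over the powers of $2$ up to $p$. In this sum the term $d=1$ equals $1$. The terms with $2\leq d\leq\log_2p$ add up to at most $2p^{-1/2}\log_2p\leq3$. In the remaining terms $p^{1/d}\leq2$, so they add up to at most $4$. Thus $\Theta(K_X,x)\leq108\log_2(2r)$. Both assertions now follow from Theorem \ref{thm3}.
\end{proof}

\section{Irreducible lattices}\label{irreducible}

For $s=1$ we have $n\leq g$, and Theorem \ref{thm1} follows from Theorem \ref{thm2}. So let $\Gamma\subset\Aut^0(D)$ be irreducible with $s\geq2$. We will show that, at a given point, subvarieties of nearly minimal degree occur only near boundedly many dyadic scales.

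By Margulis' arithmeticity theorem \cite{Mar91}, $\Gamma$ is an arithmetic subgroup of an absolutely simple adjoint group $G$ of dimension $g$ over a totally real field $E$. The factors $D_i$ correspond to the real places where $G$ is not compact. Thus $X$ is a connected Shimura variety.

Fix $x\in X$ and a point $z\in D$ over it. The point $z$ defines a circle action $h_z$, and so a polarizable $E$-linear Hodge structure, on the $\Q$-vector space $\fg=\operatorname{Lie}G$.

\begin{defin}
The \emph{support} of an $E$-linear Hodge substructure of $\fg$ is the set of real places of $E$ at which $h_z$ acts nontrivially on it.
\end{defin}

Decompose $\fg$ into simple $E$-linear Hodge structures. There are at most $g$ summands; call their supports $I_b$. By semisimplicity, every support is a union of some of the $I_b$. Set $n_b=g^3|I_b|$. These numbers depend only on $x$.

Recall from \cite{Moo98} that the weakly special subvarieties of $X$ are the images of the orbits $H(\R)^+z'$, where $H\subset\operatorname{Res}_{E/\Q}G$ is a connected semisimple $\Q$-subgroup normalized by $h_{z'}$. We use the Ax--Schanuel theorem in the following form; see \cite{GMST24} for a similar application.

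\begin{thm*}[{\cite[Theorem 1.1]{MPT19}}]
Let $q\colon\Omega\to S$ be the uniformization of a Shimura variety, and let $Y\subset\Omega$ and $V\subset S$ be algebraic subvarieties. If a component of $Y\cap q^{-1}(V)$ has dimension greater than $\dim Y+\dim V-\dim S$, then its image lies in a proper weakly special subvariety of $S$.
\end{thm*}

\begin{prop}\label{scales}
For every subvariety $W\ni x$ of dimension $d\geq1$ there is an index $b$ with $n_b\geq d$ and
\[
(K_X^d\cdot W)^{1/d}\geq\frac d{9g}\Bigl(\frac{n_b}d\Bigr)^{1/(2g)}.
\]
\end{prop}

\begin{proof}
Let $\widetilde W\ni z$ be a component of the preimage of $W$ in $D$. Let $H(\R)^+z$ be an orbit as above, of minimal dimension among those containing $\widetilde W$. It is the product of the domains of the $\Q$-simple factors of $H$. There are at most $g$ such factors, because the $E$-spans of their Lie algebras are commuting semisimple subalgebras of $\fg$. Hence one factor, with Lie algebra $\fh$ and domain $\Omega$, is such that the projection of $\widetilde W$ to $\Omega$ has dimension $d'\geq d/g$.

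Write $\Omega=\prod_{\tau\in\Sigma}\Omega_\tau$ with irreducible factors, and set $\Omega_T=\prod_{\tau\in T}\Omega_\tau$ for $T\subset\Sigma$. We claim that
\begin{equation}\label{rank}
\widetilde W\to\Omega_T\ \text{ has generic rank }\min\{d',\dim\Omega_T\}.
\end{equation}
A finite cover of $W$ projects onto a subvariety $V$ of dimension $d'$ in an arithmetic quotient $S$ of $\Omega$. By minimality, $V$ lies in no proper weakly special subvariety. Since $\fh$ is $\Q$-simple, each proper weakly special subvariety of positive dimension lies in a proper special one, and these are countable in number. So none of them passes through a very general point of $V$. If (\ref{rank}) failed, the fibre of the projection to $\Omega_T$ through a lift of such a point would have dimension greater than $\max\{0,d'-\dim\Omega_T\}$. This contradicts the Ax--Schanuel theorem for $Y=\{\mathrm{pt}\}\times\Omega_{\Sigma\setminus T}$.

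Call a simple ideal of $\fh\otimes\overline\Q$ \emph{adjacent} to a place of $E$ if it projects nontrivially to the corresponding factor of $\fg\otimes_\Q\overline\Q$. The Galois group permutes the simple ideals transitively, so all of them have the same number $\nu$ of adjacent places. Each place is adjacent to at most $g$ ideals. The elements of $\Sigma$ are the simple ideals on which $h_z$ acts nontrivially. Therefore the set $I$ of places adjacent to some element of $\Sigma$ is the support of the $E$-span of $\fh$, and $|I|\leq\nu|\Sigma|$. Moreover $\dim\Omega_\tau\leq g$ for all $\tau$. Since $\Omega$ embeds in $\prod_{i\in I}D_i$, we have $|I|\geq d'/g\geq d/g^2$. Consequently $I$ contains some $I_b$ with $n_b\geq d$.

Write $K_X=\sum K_i$, where $K_i$ is the line bundle induced by the canonical bundle of $D_i$. At a general smooth point of $\widetilde W$, let $V_i\subset T^*\widetilde W$ be the image of $T^*D_i$. These subspaces span the cotangent space and have dimension at most $g$. Each $K_{i_1}\cdots K_{i_d}\cdot W$ is an integer, and it is the integral of a product of semipositive forms. It is positive if there is a basis whose $j$-th element lies in $V_{i_j}$ for all $j$. So $K_X^d\cdot W$ is at least the number of sequences $(i_1,\dots,i_d)$ admitting such a basis.

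We build these sequences one step at a time. Suppose that $j<d$ independent covectors have been chosen, with span $U$. The next index can be any $i$ with $V_i\not\subset U$. There are always at least $(d-j)/g$ such indices.

If $j\leq d/(2g)$, there are also at least $|I|/(2g^2)$ of them. Indeed, let $T\subset\Sigma$ consist of the $\tau$ adjacent to some $i$ with $V_i\subset U$. When $\tau$ is adjacent to $i$, the covectors coming from $\Omega_\tau$ lie in $V_i$. So the rank in (\ref{rank}) is at most $j\leq d'/2$, and this forces $\dim\Omega_T\leq\frac12\dim\Omega$. Hence $|\Sigma\setminus T|\geq|\Sigma|/(2g)$. Every place adjacent to an element of $\Sigma\setminus T$ is an allowed index, and there are at least $\nu|\Sigma|/(2g^2)\geq|I|/(2g^2)$ such places.

Multiplying these bounds, we get
\[
K_X^d\cdot W\geq\frac{d!}{g^d}\max\Bigl\{1,\frac{|I|}{2gd}\Bigr\}^{d/(2g)}\geq\Bigl(\frac d{3g}\Bigr)^d\Bigl(\frac{n_b}{2g^4d}\Bigr)^{d/(2g)}.
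\]
The statement follows, because $(2g^4)^{1/(2g)}\leq3$ for $g\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For fixed $b$, the bound in Proposition \ref{scales} increases with $d$. So for each $j$ there is $b$ with $n_b\geq2^j$ and $2^j/\sigma_j(x)\leq9g\,(2^j/n_b)^{1/(2g)}$. There are at most $g$ indices $b$, and therefore
\[
\Theta(K_X,x)\leq9g\sum_b\sum_{2^j\leq n_b}\Bigl(\frac{2^j}{n_b}\Bigr)^{1/(2g)}\leq\frac{9g^2}{1-2^{-1/(2g)}}\leq36g^3.
\]
By Theorem \ref{thm3}, $mK_X$ is very ample for all $m\geq720g^3+4$.
\end{proof}

\end{document}
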